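\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\rl}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\prj}{\mathbb{P}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sK}{\mathsf{K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Log $K$-stability and K\"ahler--Einstein metrics with cone angles larger than $2\pi$}
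\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the log Yau--Tian--Donaldson conjecture on Fano manifolds when some of the cone angles exceed $2\pi$, so that the relevant energy functionals are no longer convex. Our main result is that the valuative stability condition $\delta>1$ still implies the existence of a K\"ahler--Einstein metric with cone singularities, for almost every choice of angles whose excess over $2\pi$ lies in an explicit range depending only on the dimension.

We also show that these metrics cannot in general be found by minimisation: on $\prj^2$ there is an open set of stable angles for which the Ding functional and the $K$-energy are unbounded below. We find the metrics as min-max critical points. Stability provides the necessary topology, by forcing a certain space of degenerations to have Euler characteristic zero.
\end{abstract}

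\tableofcontents

\section{Introduction and the statement of the results}

\subsection{K\"ahler--Einstein metrics with cone singularities and log $K$-stability}

The log Yau--Tian--Donaldson conjecture relates canonical K\"ahler metrics with cone angle $2\pi\beta$ along a divisor to the log $K$-stability introduced by Donaldson \cite{don}. For Fano manifolds and $0<\beta\le1$ it is a theorem \cite{cds,tian,bbj}. For general polarisations and no divisor, its uniform version was recently proved by Trusiani \cite{tru}.

Both sides of the conjecture make sense for every $\beta>0$, and large angles occur naturally. Hashimoto \cite{has} showed that, on certain $\prj^1$-bundles, a momentum-constructed constant scalar curvature K\"ahler metric with a cone singularity exists exactly when the log Futaki invariant vanishes, and in some of his examples this forces $\beta>1$. For such angles the Ricci current has a negative part, and the energy functionals lose their geodesic convexity. The known proofs of the conjecture then cease to apply. This paper asks whether stability still produces a metric.

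Let $X$ be a Fano manifold of dimension $n$ and put $L:=-K_X$. Let $D_1,\dots,D_r$ be prime divisors with $D_i\equiv m_iL$. They need not be smooth or have normal crossings. For $\beta\in\rl_{>0}^r$ we write
\[
b_i:=\beta_i-1,\qquad \Delta_\beta:=\sum_i(1-\beta_i)D_i,\qquad \lambda(\beta):=1+\sum_i b_im_i ,
\]
so that $-(K_X+\Delta_\beta)\equiv\lambda(\beta)L$. We are interested in the case $\lambda(\beta)>0$.

Fix a K\"ahler form $\omega\in c_1(L)$ and the probability volume form $dV$ with $\Ric (dV)=\omega$. Factors of $2\pi$ are absorbed into $dd^c$ and $\Ric$. Choose functions $\chi_i\le0$ with $dd^c\chi_i=[D_i]-m_i\omega$, and put
\[
\mu_\beta:=e^{\sum_i b_i\chi_i}dV,\qquad \omega_\varphi:=\omega+dd^c\varphi,\qquad \MA(\varphi):=V^{-1}\omega_\varphi^n,\qquad V:=(L^n).
\]

\begin{definition}\label{defke}
A \textbf{K\"ahler--Einstein metric with cone angles $2\pi\beta$} is a current $\omega_\varphi$, with $\varphi$ continuous and $\omega$-psh, such that for some constant $Z>0$
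\begin{equation}\label{ke}
\MA(\varphi)=Z^{-1}e^{-\lambda(\beta)\varphi}\mu_\beta .
\end{equation}
\end{definition}

Such a current is a smooth K\"ahler metric away from the divisors \cite[Appendix B]{bbegz}. Its volume form is comparable to $\prod_i|s_i|^{2\beta_i-2}dV$, where $s_i$ defines $D_i$, and it satisfies $\Ric(\omega_\varphi)=\lambda(\beta)\omega_\varphi+[\Delta_\beta]$. This is the usual weak notion, and we do not claim any finer asymptotics along the divisors.

We use the valuative form of stability. For a divisorial valuation $v$ on $X$, let $A_\beta(v):=A_X(v)+\sum_ib_iv(D_i)$ be the log discrepancy of $(X,\Delta_\beta)$, and let $S(v):=V^{-1}\int_0^\infty\mathrm{vol}(L;v\ge x)\,dx$. Put
\[
\delta(\beta):=\inf_v\frac{A_\beta(v)}{\lambda(\beta)S(v)} .
\]
We call $\beta$ \textbf{stable} if $\lambda(\beta)>0$ and $\delta(\beta)>1$. When all $\beta_i\le1$, this is uniform log $K$-stability \cite{fo,bj}. For arbitrary angles it is equivalent to uniform Ding stability \cite{ltw}.

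\subsection{Existence for cone angles larger than $2\pi$}

Put $\kappa_n:=n^n/(n+1)^{n+1}$. Our main result is the following.

\begin{theorem}\label{main}
Suppose that some $\beta^0\in(0,1]^r$ is stable. Then, for almost every stable $\beta\in\rl^r_{>0}$ with
\begin{equation}\label{window}
\sum_{\beta_i>1}(\beta_i-1)m_i<\kappa_n\,\lambda(\beta),
\end{equation}
there exists a K\"ahler--Einstein metric with cone angles $2\pi\beta$.
\end{theorem}

The hypothesis on $\beta^0$ is mild. It holds if $\sum D_i$ has simple normal crossings and $\sum m_i>1$, because $\delta(t,\dots,t)\to\infty$ as $\lambda(t,\dots,t)\to0^+$. It also holds for a smooth anticanonical divisor when $n\ge2$, by \cite{ber,bbj}. In the classical setting we thus obtain the following.

\begin{corollary}
Let $n\ge2$, and let $D\in|-mK_X|$ be smooth, with $m\in\mathbb N$. For almost every $\beta$ with
\[
1<\beta<1+\frac{\kappa_n}{(1-\kappa_n)m},
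\]
the condition $\delta(\beta)>1$ implies that $X$ admits a K\"ahler--Einstein metric with cone angle $2\pi\beta$ along $D$.
\end{corollary}

\subsection{Stable pairs with unbounded energy}

For effective boundaries, stability is equivalent to the coercivity of the Ding functional \cite{bbj,zhang,dz26}, and the metric is its minimiser. Our second result shows that this equivalence fails in the range of Theorem \ref{main}.

\begin{theorem}\label{example}
On $X=\prj^2$, let $D_1=\{yz=x^2\}$, $D_2=\{yz=x^2+z^2\}$ and $D_3=\{x=0\}$, and let $D_4$ be a smooth quartic. Then $\beta^0=(1,1,1,\frac13)$ is stable. Moreover, there is a nonempty open set of stable $\beta$ satisfying \eqref{window} for which the Ding functional and the log $K$-energy are unbounded below.
\end{theorem}

For almost every $\beta$ in this open set, Theorem \ref{main} gives a K\"ahler--Einstein metric which minimises neither functional. The example also shows that the equality between $\delta$ and the optimal Moser--Trudinger exponent \cite{zhang,dz26} does not extend to volume forms with zeros.

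\begin{remark}
We compare these results with the literature.
\begin{enumerate}
\item On Riemann surfaces, stability is Troyanov's subcritical condition, which gives coercivity for all angles \cite{tro}. Min-max methods are used there for \emph{unstable} data \cite{djlw,bdm}. We borrow from these works the use of Struwe's monotonicity trick \cite{str}.
\item Zheng \cite{zheng} developed a priori estimates for angles larger than $2\pi$, and obtained K\"ahler--Einstein metrics under a properness assumption. Darvas and Zhang \cite{dz24} showed that $\delta$ controls the Ding functional along rays for measures such as $\mu_\beta$. Their existence theorem requires convexity.
\item Paul, Sun and Zhang \cite{psz} showed that one-parameter subgroups do not detect whether a difference of Kempf--Ness functions is bounded below. One needs arcs instead \cite{dr}. Theorem \ref{example} is a geometric instance of this failure, while Theorem \ref{main} shows that critical points survive it.
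\item The passage from the partial $C^0$ estimate to functions on a group goes back to Tian and Paul \cite{tian,paul}. The Euler characteristic computation in \S\ref{seceuler} is modelled on A'Campo's computation for the monodromy \cite{ac}.
\end{enumerate}
\end{remark}

\begin{remark}
We do not know whether the bound \eqref{window} or the words ``almost every'' can be removed. Our proof uses the Einstein condition, and does not treat general polarisations.
\end{remark}

\subsection{Organisation of the paper}

In \S\ref{secpre} we recall the functionals and the results that we quote. In \S\ref{secred} we construct a map from all potentials to a single space of Bergman potentials, which raises the energy by at most a constant. This is where \eqref{window} is used.

In \S\ref{sectop} we compactify the Bergman space and study the part of its boundary along which the energy tends to $-\infty$. It is covered by pieces on which a circle acts by rotating degenerating families. A fixed point of this action would be a destabilising one-parameter subgroup. Stability therefore forces the Euler characteristic to vanish, and this yields a nontrivial cycle of very low energy.

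We prove Theorem \ref{main} in \S\ref{secmain} by a min-max argument over the chains that bound this cycle. Theorem \ref{example} is proved in \S\ref{secex}.

\section{Energy functionals and known results}\label{secpre}

Let $\cP$ be the convex set of continuous $\omega$-psh functions with $\int\varphi\,\omega^n=0$, with the uniform topology. We identify $\cP$ with the space of continuous $\omega$-psh functions modulo constants. The Monge--Amp\`ere energy is
\[
E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int\varphi\,\omega_\varphi^j\wedge\omega^{n-j}.
\]
It is increasing and concave, with derivative $\MA$. Put
\[
\cJ(\psi,\varphi):=E(\psi)-E(\varphi)+\int(\varphi-\psi)\MA(\psi)\ge0,\qquad J(\varphi):=\cJ(0,\varphi).
\]
The quantity $\cJ(\psi,\varphi)$ vanishes only if $\varphi-\psi$ is constant, and
\begin{equation}\label{IJ}
I(\psi,\varphi):=\int(\varphi-\psi)\big(\MA(\psi)-\MA(\varphi)\big)\le(n+1)\cJ(\psi,\varphi).
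\end{equation}
A functional is \textbf{coercive} if it is at least $\eta J-C$ for some $\eta,C>0$.

With $\lambda=\lambda(\beta)$, the \textbf{Ding functional} and the \textbf{log $K$-energy} are
\begin{align*}
\cD_\beta(\varphi)&:=-\log\int e^{-\lambda\varphi}d\mu_\beta-\lambda E(\varphi),\\
M_\beta(\varphi)&:=\Ent(\MA(\varphi)\,|\,\mu_\beta)+\lambda\Big(\int\varphi\,\MA(\varphi)-E(\varphi)\Big),
\end{align*}
where $\Ent(\nu|\mu)=\int\log(d\nu/d\mu)\,d\nu$. We evaluate $M_\beta$ only on smooth K\"ahler potentials. Jensen's inequality gives $\cD_\beta\le M_\beta$, and H\"older's inequality shows that $\cD_\beta(\varphi)$ is concave in $\beta$. Writing $M$ for the usual $K$-energy, we have
\begin{equation}\label{Mlin}
M_\beta(\varphi)=M(\varphi)-\sum_ib_i\Big(\int(\chi_i-m_i\varphi)\MA(\varphi)+m_iE(\varphi)\Big).
\end{equation}

We recall from \cite{bj} that
\begin{equation}\label{TS}
v(D_i)\le(n+1)m_iS(v).
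\end{equation}
Hence $\inf_vA_\beta(v)/S(v)-\lambda(\beta)$ is a concave Lipschitz function of $\beta$. In particular the stable $\beta$ form an open convex set. For each of them $\mu_\beta$ has $L^p$ density for some $p>1$.

We shall use the following results.

\begin{description}
\item[(A) Compactness \cite{bbegz,kol}.] A sequence $\varphi_j\in\cP$ with $J(\varphi_j)$ bounded has a subsequence converging in $L^1$ to a potential $\varphi$ of finite energy. Along it, $\limsup E(\varphi_j)\le E(\varphi)$, and $e^{-a\varphi_j}\to e^{-a\varphi}$ in $L^q$ for all $a,q<\infty$. Moreover, a probability measure with $L^p$ density, $p>1$, equals $\MA(\psi)$ for a unique $\psi\in\cP$, and $\psi$ depends continuously on the density.

\item[(B) Coercivity \cite{bbj}.] Let $\beta\in(0,1]^r$, and let $0<c\le\lambda(\beta)$ be rational, or equal to $\lambda(\beta)$. If $c<\inf_vA_\beta(v)/S(v)$, then $-\log\int e^{-c\varphi}d\mu_\beta-cE(\varphi)$ is coercive.

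\item[(C) The convex case \cite{bern,bbegz,bbj}.] Let $0<c<1$. Let $\xi$ be a $(1-c)\omega$-psh function, locally bounded off a divisor, with $e^{-\xi}$ integrable. Suppose that $\eta\mapsto-\log\int e^{-c\eta-\xi}dV-cE(\eta)$ is coercive. Then $\MA(\psi)=Z^{-1}e^{-c\psi-\xi}dV$ has a unique solution $\psi\in\cP$. It minimises this functional, and it is a smooth K\"ahler potential if $\xi$ is smooth.

\item[(D) Slopes along rays {\cite[Theorem 1.5]{dz24}}.] If $\beta$ is stable and rational, then $\liminf_{s\to\infty}\cD_\beta(\varphi_s)/s\ge0$ for every subgeodesic ray $(\varphi_s)$ of linear growth.

\item[(E) The partial $C^0$ estimate \cite{ls,zhang2}.] Given $c_1>0$, for every sufficiently divisible $k$ there is $C$ with the following property. If $\omega'\in c_1(L)$ is a K\"ahler metric with $\Ric(\omega')\ge c_1\omega'$, and $(\sigma_a)$ is an $L^2$-orthonormal basis of $H^0(X,kL)$ for a hermitian metric with curvature $k\omega'$, then
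\[
C^{-1}\le\sum_a|\sigma_a|^2\le C,\qquad\sum_a|\nabla\sigma_a|^2\le C .
\]
\end{description}

For such $\omega'$, the lower bound for the Green function also gives
\begin{equation}\label{green0}
\sup w\le V^{-1}\int w\,\omega'^n+C\qquad\text{for all $\omega'$-psh $w$},
\end{equation}
with $C$ depending only on $n$ and $c_1$.

\section{Reduction to a space of Bergman potentials}\label{secred}

\subsection{Choice of constants}

Fix a stable $\beta^*$ satisfying \eqref{window}. Choose rational numbers $a_i>\max(1-\beta_i^*,0)$, very close to this maximum, and put
\[
\mu':=e^{-\sum a_i\chi_i}dV,\qquad\lambda':=1-\sum_ia_im_i .
\]
These are the data of the effective boundary $\sum a_iD_i$. We write $M'$ for its log $K$-energy. For $\beta$ near $\beta^*$ we have $a_i+b_i>0$, and
\[
\mu_\beta=e^{\chi}\mu',\qquad\lambda(\beta)=\lambda'+\epsilon,\qquad\text{where }\ \chi:=\sum(a_i+b_i)\chi_i,\quad\epsilon:=\sum(a_i+b_i)m_i .
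\]
The function $\chi$ is $\epsilon\omega$-psh.

By \eqref{window} we may assume that $0<\epsilon<\kappa_n\lambda(\beta)$ at $\beta^*$. The function $(c+\epsilon)^{n+1}/c^n$ takes the value $\epsilon/\kappa_n$ at $c=n\epsilon$. We can therefore choose rational numbers $0<c_1<c_2$, and a small ball $O$ of stable angles around $\beta^*$, such that
\begin{equation}\label{cwin}
\frac{(c+\epsilon)^{n+1}}{c^n}<\lambda(\beta)\qquad\text{for all }c\in[c_1,c_2],\ \beta\in O .
\end{equation}
This implies $c+(n+1)\epsilon<\lambda(\beta)$, and in particular $c<\lambda'$. We put $\tau_c:=\lambda'-c>0$.

In this section, $C$ denotes constants that do not depend on $c\in[c_1,c_2]$, on $\beta\in O$, or on the potentials.

\subsection{An implicit Ricci iteration}

By stability and \eqref{TS}, the log discrepancy of $(X,\sum a_iD_i)$ at any $v$ is at least $(\lambda(\beta)-(n+1)\epsilon)S(v)$, and $\lambda(\beta)-(n+1)\epsilon>c_2$. By (B) and H\"older's inequality, the functional
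\begin{equation}\label{twD}
\eta\longmapsto-\log\int e^{-c\eta-\tau_c\varphi}d\mu'-cE(\eta)-\tau_cE(\varphi)
\end{equation}
is coercive for each $\varphi\in\cP$, uniformly in $c$ and locally uniformly in $\varphi$. The weight $\xi=\sum a_i\chi_i+\tau_c\varphi$ is $(1-c)\omega$-psh. By (C), the minimiser $\psi=\psi_c(\varphi)$ of \eqref{twD} is the unique solution of
\begin{equation}\label{iter}
\MA(\psi)=Z^{-1}e^{-c\psi-\tau_c\varphi}\mu' .
\end{equation}
This is one step of a Ricci iteration in the sense of Rubinstein \cite{rub}. By (A) and uniqueness, $\psi$ and the density of $\MA(\psi)$ depend continuously on $(c,\varphi)$. The minimum value of \eqref{twD} is
\[
d_c(\varphi):=-\log Z-cE(\psi)-\tau_cE(\varphi).
\]

Let $\cB$ be the space of hermitian inner products on $H^0(X,kL)$ modulo scale. Let $h$ be a hermitian metric on $L$ with curvature $\omega$. An inner product $H$ with orthonormal basis $(\sigma_a)$ has the \textbf{Bergman potential}
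\[
\varphi_H:=\frac1k\log\sum_a|\sigma_a|^2_{h^k}.
\]
We write $M_\beta(H)$ for $M_\beta(\varphi_H)$, and similarly for the other functionals. Define a continuous map
\[
\Pi_c:\cP\to\cB,\qquad\|\sigma\|^2_{\Pi_c\varphi}:=\int|\sigma|_{h^k}^2e^{-k\psi}\MA(\psi),\qquad\psi=\psi_c(\varphi).
\]
Define also
\[
\Theta(H):=\sup_{\|\sigma\|_H=1}\int-\log\big(|\sigma|_{h^k}^2e^{-k\varphi_H}\big)\MA(\varphi_H)\ \ge0 .
\]
We now fix $k$ as in (E), such that $kL$ is very ample and each $(k/m_i)D_i$ belongs to $|kL|$.

\begin{lemma}\label{lembergman}
Let $\psi=\psi_c(\varphi)$ and $H=\Pi_c\varphi$. Then:
\begin{enumerate}
\item $|\varphi_H-\psi|\le C$ and $\MA(\varphi_H)\le C\,\MA(\psi)$;
\item $\sup w\le\int w\,\MA(\varphi_H)+C$ whenever $w$ is $\omega_\psi$-psh or $\omega_{\varphi_H}$-psh;
\item $\Theta(H)\le C$;
\item $M'(H)+\tau_c\cJ(\varphi_H,\varphi)\le d_c(\varphi)+C$, whereas $M'(\eta)+\tau_c\cJ(\eta,\varphi)\ge d_c(\varphi)$ for every smooth K\"ahler potential $\eta$.
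\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_j$ be smooth $(1-c)\omega$-psh functions decreasing to $\xi$. The corresponding functionals in (C) are uniformly coercive and uniformly bounded at $0$. Their minimisers $\psi_j$ are smooth, and
\[
\Ric(\omega_{\psi_j})=c\,\omega_{\psi_j}+(1-c)\omega+dd^c\xi_j\ge c_1\omega_{\psi_j}.
\]
By (A) and uniqueness, $\psi_j\to\psi$ uniformly, and the Monge--Amp\`ere densities converge in $L^p$.

By (E), the Bergman potential of $\psi_j$ differs from $\psi_j$ by at most $C$, and its K\"ahler form is at most $C\omega_{\psi_j}$. Passing to the limit gives $|\varphi_H-\psi|\le C$ and $\omega_{\varphi_H}\le C\omega_\psi$. This proves the first item.

If $w$ is $\omega_\psi$-psh, we apply \eqref{green0} to $w+\psi-\psi_j$ and obtain $\int(\sup w-w)\MA(\psi)\le C$. The second item follows from this and the first item.

If $\|\sigma\|_H=1$, then $\frac1k\log|\sigma|_{h^k}^2-\varphi_H$ is $\omega_{\varphi_H}$-psh. Its supremum is at least $-C$, by the definition of $H$ and the first item. The third item now follows from the second.

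Finally, \eqref{iter} gives
\begin{align*}
M'(\eta)+\tau_c\cJ(\eta,\varphi)&=\Ent(\MA(\eta)|\mu')+\int(c\eta+\tau_c\varphi)\MA(\eta)-cE(\eta)-\tau_cE(\varphi)\\
&=d_c(\varphi)+\Ent(\MA(\eta)|\MA(\psi))+c\int(\eta-\psi)\MA(\eta)-c\big(E(\eta)-E(\psi)\big).
\end{align*}
By Jensen's inequality, the first line is at least the value of \eqref{twD} at $\eta$, and so at least $d_c(\varphi)$. For $\eta=\varphi_H$, the second line is at most $d_c(\varphi)+C$ by the first item.
\end{proof}

\subsection{The energy estimate}

The map $\Pi_c$ was defined using an effective boundary. We now show that it also controls the non-convex functionals.

\begin{proposition}\label{propenergy}
For all $\varphi\in\cP$, $c\in[c_1,c_2]$ and $\beta\in O$, we have $M_\beta(\Pi_c\varphi)\le\cD_\beta(\varphi)+C$.
\end{proposition}

\begin{proof}
Write $\psi=\psi_c(\varphi)$, $H=\Pi_c\varphi$ and $\lambda=\lambda(\beta)$. Add a constant to $\varphi$ so that $u:=\varphi-\psi$ has supremum $0$. Put
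\[
e:=E(\psi)-E(\varphi)\ge0,\qquad\rho:=\chi-\epsilon\psi .
\]
The function $\rho$ is $\epsilon\omega_\psi$-psh.

We first bound $M_\beta(H)$ from above. The first two items of Lemma \ref{lembergman} give $\cJ(\varphi_H,\varphi)\ge e-C$. Since $d_c(\varphi)=-\log Z-\lambda'E(\psi)+\tau_ce$, the fourth item gives
\[
M'(H)\le-\log Z-\lambda'E(\psi)+C .
\]
We also have $M_\beta(H)=M'(H)-\int(\chi-\epsilon\varphi_H)\MA(\varphi_H)-\epsilon E(\varphi_H)$. Applying the second item to $\rho/\epsilon$, we get
\begin{equation}\label{up}
M_\beta(H)\le-\log Z-\sup\rho-\lambda E(\psi)+C .
\end{equation}

Next we bound $\cD_\beta(\varphi)$ from below. By \eqref{iter}, $e^{-\lambda\varphi}\mu_\beta=Ze^{-(c+\epsilon)u+\rho}\MA(\psi)$. Hence
\begin{equation}\label{low}
\cD_\beta(\varphi)\ge-\log Z-\sup\rho-\lambda E(\psi)+\lambda e-\log\int e^{-(c+\epsilon)u}\MA(\psi).
\end{equation}
It remains to show that the last logarithm is at most $\lambda e$. Since $\psi$ minimises \eqref{twD}, every continuous $\omega_\psi$-psh function $w$ satisfies
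\begin{equation}\label{MT}
\log\int e^{-cw}\MA(\psi)\le c\big(E(\psi)-E(\psi+w)\big).
\end{equation}
We raise the exponent in \eqref{MT} by using envelopes; compare \cite{bb22,dgl}.

For $t\ge1$, let $w_t\le0$ be the largest $\omega_\psi$-psh function below $tu$, and put $y(t):=E(\psi)-E(\psi+w_t)$. Then $y(1)=e$. By \cite{bb10}, the measure $\MA(\psi+w_t)$ is supported on $\{w_t=tu\}$, and $y$ is differentiable with
\[
y'(t)=\int(-u)\MA(\psi+w_t)=\frac1t\int(-w_t)\MA(\psi+w_t)\le\frac{n+1}t\,y(t).
\]
The last inequality holds because $y(t)$ is the average of $n+1$ nonnegative mixed integrals of $-w_t$, one of which is $\int(-w_t)\MA(\psi+w_t)$. Thus $y(t)\le t^{n+1}e$.

Take $t=(c+\epsilon)/c$. Using $w_t\le tu$, \eqref{MT} and \eqref{cwin}, we obtain
\[
\log\int e^{-(c+\epsilon)u}\MA(\psi)\le\log\int e^{-cw_t}\MA(\psi)\le\frac{(c+\epsilon)^{n+1}}{c^n}\,e\le\lambda e .
\]
Comparing \eqref{up} and \eqref{low} completes the proof.
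\end{proof}

\subsection{Tame sets}

We shall need a region of $\cB$ which contains the image of $\Pi_{c_2}$, and within which $\Pi_{c_2}$ can be deformed to the identity. Put $\tau:=\tau_{c_2}$, and define
\[
\Lambda(H):=\sup_{H'\in\cB}\big\{M'(H)-M'(H')-\tau\cJ(\varphi_{H'},\varphi_H)\big\}.
\]
By the last item of Lemma \ref{lembergman}, $\Lambda(H)$ is finite, and
\begin{equation}\label{Lam}
\big|\Lambda(H)-\big(M'(H)-d_{c_2}(\varphi_H)\big)\big|\le C .
\end{equation}

\begin{definition}
A subset of $\cB$ is \textbf{tame} if $\Lambda$ and $\Theta$ are bounded above on it.
\end{definition}

Let $\mathrm{dist}(H,H')$ be the difference between the logarithms of the largest and the smallest eigenvalue of $H$ with respect to $H'$.

\begin{lemma}\label{lemdist}
We have $\mathrm{dist}(H,H')\le kI(\varphi_H,\varphi_{H'})+\Theta(H)+\Theta(H')$.
\end{lemma}

\begin{proof}
Choose an $H'$-orthonormal basis $(\sigma_a)$ such that $(e^{\ell_a/2}\sigma_a)$ is $H$-orthonormal. For each $a$ we have $k\varphi_H\ge\ell_a+\log|\sigma_a|_{h^k}^2$. Therefore
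\[
k\int(\varphi_H-\varphi_{H'})\MA(\varphi_{H'})\ge\max_a\ell_a-\Theta(H').
\]
Exchange $H$ and $H'$, and add the two inequalities.
\end{proof}

\begin{proposition}\label{proptame}
The set $\Pi_{c_2}(\cP)$ is tame. If $W\subset\cB$ is tame, then so is $\{\Pi_c\varphi_H: H\in W,\ c\in[c_1,c_2]\}$, and $\mathrm{dist}(H,\Pi_{c_1}\varphi_H)$ is bounded for $H\in W$.
\end{proposition}

\begin{proof}
The bounds on $\Theta$ are in Lemma \ref{lembergman}. Let $\varphi\in\cP$ and $H_c:=\Pi_c\varphi$. We claim that, for any real number $A$,
\begin{equation}\label{claim}
M'(H_c)+\tau\cJ(\varphi_{H_c},\varphi)\le d_{c_2}(\varphi)+A\quad\Longrightarrow\quad\Lambda(H_c)\le A+C .
\end{equation}
Indeed, write $\varphi'=\varphi_{H_c}$. For any Bergman potential $\eta$, the second item of Lemma \ref{lembergman} gives
\begin{align*}
\cJ(\eta,\varphi')-\cJ(\eta,\varphi)&=E(\varphi)-E(\varphi')-\int(\varphi-\varphi')\MA(\eta)\\
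&\ge E(\varphi)-E(\varphi')-\sup(\varphi-\varphi')\ \ge\ -\cJ(\varphi',\varphi)-C .
\end{align*}
By the fourth item, it follows that
\[
M'(\eta)+\tau\cJ(\eta,\varphi')\ge d_{c_2}(\varphi)-\tau\cJ(\varphi',\varphi)-C\ge M'(\varphi')-A-C .
\]
This proves \eqref{claim}. For $c=c_2$ its hypothesis holds with $A=C$, so $\Pi_{c_2}(\cP)$ is tame.

Now let $\varphi=\varphi_H$ with $H\in W$. Taking $\eta=\varphi$ in Lemma \ref{lembergman} gives $d_c(\varphi)\le M'(H)$. By \eqref{Lam},
\begin{equation}\label{chain}
M'(H_c)+\tau_c\cJ(\varphi_{H_c},\varphi)\le M'(H)+C\le d_{c_2}(\varphi)+\Lambda(H)+C .
\end{equation}
Since $\tau_c\ge\tau$, the implication \eqref{claim} bounds $\Lambda(H_c)$.

Finally, take $c=c_1$ in \eqref{chain}, and subtract the inequality $M'(H_{c_1})+\tau\cJ(\varphi_{H_{c_1}},\varphi)\ge d_{c_2}(\varphi)$. We get
\[
(c_2-c_1)\cJ(\varphi_{H_{c_1}},\varphi)\le\Lambda(H)+C .
\]
The distance bound follows from \eqref{IJ} and Lemma \ref{lemdist}.
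\end{proof}

\section{Topology of the sublevel sets}\label{sectop}

\subsection{A compactification of the Bergman space}

Fix a basis of $H^0(X,kL)$, written as a column vector $\sigma$ of length $N$. Put $G:=SL(N,\cx)$ and $\sK:=SU(N)$. Declaring $g\sigma$ to be orthonormal identifies $\cB$ with $\sK\backslash G$. For any nonzero $N\times N$ matrix $g$ we write $\varphi_g:=\frac1k\log|g\sigma|_{h^k}^2$. We let $G$ act on itself on the left.

We recall two formulae. First, the $K$-energy $M(\varphi_g)$ is, up to a bounded function, a rational linear combination of functions $\log\|g\cdot v\|^2$, where each $v$ is a nonzero vector in a representation of $G$; see \cite{paul} and \cite[Theorem C]{bhj}.

Second, let $\langle\varphi_0,\dots,\varphi_n\rangle$ be the mixed energy. It is symmetric, it vanishes at $(0,\dots,0)$, and
\[
\langle\varphi_0,\varphi_1,\dots,\varphi_n\rangle-\langle\varphi_0',\varphi_1,\dots,\varphi_n\rangle=V^{-1}\int(\varphi_0-\varphi_0')\,\omega_{\varphi_1}\wedge\dots\wedge\omega_{\varphi_n}.
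\]
In particular $E(\varphi)=\langle\varphi,\dots,\varphi\rangle/(n+1)$. Let $R$ be the Chow form of $X$, regarded as a polynomial in $n+1$ sections of $kL$. For $g_1,\dots,g_n\in G$ and any nonzero matrix $g_0$, we have
\begin{equation}\label{chow}
\langle\varphi_{g_0},\dots,\varphi_{g_n}\rangle=\frac1{Vk^{n+1}}\log\|(g_0,\dots,g_n)\cdot R\|^2+O(1).
\end{equation}
This is the classical expression of the mixed energy as a Mahler measure of $R$, combined with the comparison between Mahler measure and norm; see \cite{paul} and \cite[\S5]{bhj}. Taking $g_0$ of rank one covers the function $\frac1k\log|s|_{h^k}^2$ for any nonzero $s\in H^0(X,kL)$. In particular it covers $\chi_i/m_i$, up to a constant.

\begin{lemma}\label{lemchow}
Let $Y$ be an irreducible variety, and let $v,v'$ be nowhere vanishing morphisms from $Y$ to representations $U,U'$ of $G$. Put
\[
\Phi(g):=\sup_{y\in Y}\log\frac{\|g\cdot v(y)\|}{\|g\cdot v'(y)\|}.
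\]
There are a projective $G$-variety $\mathcal C$, a point $y_0\in\mathcal C$ and an invariant Zariski closed subset $\mathcal C_0\subset\mathcal C$ with the following property. The function $\Phi$ is bounded above on a set $W\subset G$ if and only if the closure of $W\cdot y_0$, in the classical topology, does not meet $\mathcal C_0$.
\end{lemma}

\begin{proof}
Let $Y_0\subset\prj(U\oplus U')$ be the closure of the image of $[v:v']$. Let $y_0$ be its point in the Chow variety $\mathcal C$, and let $\mathcal C_0$ consist of the cycles that meet $\prj(U\oplus0)$. Then $\Phi$ is bounded above on $W$ exactly when the varieties $gY_0$, for $g\in W$, stay at a positive distance from $\prj(U\oplus0)$. The support of a cycle is continuous on $\mathcal C$ for the Hausdorff distance, which gives the claim.
\end{proof}

Suppose that $\overline G$ is a smooth projective equivariant compactification of $G$ whose boundary has simple normal crossings. For each boundary component $\Gamma$, let $s_\Gamma$ be the canonical section of $\mathcal O(\Gamma)$. We put $r_\Gamma:=|s_\Gamma|\le1$, using a $\sK$-invariant hermitian metric.

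\begin{proposition}\label{propcpt}
There are such a compactification $\overline G$, a set $\cZ$ of boundary components, and affine functions $w_\Gamma(\beta)$, such that:
\begin{enumerate}
\item $M_\beta(\varphi_g)=\sum_\Gamma w_\Gamma(\beta)\log r_\Gamma(g)^{-2}+O(1)$, locally uniformly in $\beta$;
\item a subset of $\cB$ is tame if and only if $r_\Gamma$ is bounded away from $0$ on it for every $\Gamma\in\cZ$;
\item $w_\Gamma(\beta^0)>0$ for every $\Gamma\notin\cZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{Mlin} and the two formulae above,
\[
M_\beta(\varphi_g)=\sum_j\gamma_j(\beta)\log\|g\cdot v_j\|^2+O(1),
\]
for finitely many vectors $v_j$ and affine functions $\gamma_j$ with rational coefficients.

The same formulae apply to the expressions whose suprema define $\Lambda$ and $\Theta$. Up to bounded errors, each is a rational combination of functions $\log\|g\cdot v(y)\|^2$. For $\Lambda$, the variable $y\in G$ represents $H'$, and we use that $a_i$ and $\tau$ are rational. For $\Theta$, the variable $y$ is a nonzero section. Taking tensor powers and tensor products, we see that $\Lambda$ and $\Theta$ are, up to bounded errors, positive multiples of functions as in Lemma \ref{lemchow}.

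By equivariant resolution of singularities, choose $\overline G$ so that the maps $g\mapsto[g\cdot v_j]$, and the two maps $g\mapsto g\cdot y_0$, extend to morphisms. The preimages of the two sets $\mathcal C_0$ do not meet $G$, because $\Lambda$ and $\Theta$ are finite. After further equivariant blow-ups in the boundary, the union of these preimages is a union of boundary components. We call this set of components $\cZ$. This gives the second item.

Each $g\cdot v_j$ is a rational section of a line bundle on $\overline G$, without zeros or poles on $G$. This gives the first item.

For the third item, let $g$ tend transversally to a general point of $\Gamma\notin\cZ$. Then $g$ stays in a tame set and leaves every compact subset of $G$. By Lemma \ref{lemdist}, $J(\varphi_g)\to\infty$. Since $M_{\beta^0}\ge\cD_{\beta^0}$, and the latter is coercive by (B), we get $M_{\beta^0}(\varphi_g)\to+\infty$.
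\end{proof}

By the third item, the equations $w_\Gamma(\beta)=0$, for $\Gamma\notin\cZ$, define finitely many proper affine subspaces. A \textbf{chamber} is a connected component of the complement of their union in $O$. We fix a chamber, and put
\[
\cN:=\{\Gamma\notin\cZ:\ w_\Gamma<0\text{ on the chamber}\}.
\]

\subsection{Stability and the Euler characteristic}\label{seceuler}

Let $\widetilde G$ be the real oriented blow-up of $\overline G$ along its boundary. A point of $\widetilde G$ is a point $p\in\overline G$, together with unit vectors $\theta_\Gamma\in\mathcal O(\Gamma)_p$ such that $s_\Gamma(p)\in\rl_{\ge0}\,\theta_\Gamma$ for all $\Gamma$. This is a compact manifold with corners, with interior $G$, and $\sK$ acts on it.

We use the following standard linearisation. Suppose that a compact abelian subgroup of $\sK$ fixes $p$. By averaging, there are holomorphic coordinates centred at $p$ in which the subgroup acts diagonally, and which include a local equation $z_\Gamma$ of each $\Gamma$ through $p$. Let $g_p$ be a point with all $z_\Gamma$ small and nonzero, and all other coordinates zero. Then $g_p\in G$.

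If an element of $\sK$ fixes $(p,\theta)$, then it acts trivially on the coordinates $z_\Gamma$. It therefore fixes $g_p$, and is the identity. So $\sK$ acts freely, and $\overline\cB:=\sK\backslash\widetilde G$ is a compact manifold with corners with interior $\cB$. Let $F_\Gamma:=\{r_\Gamma=0\}$ be its faces, and put
\[
\cL:=\bigcup_{\Gamma\in\cN}F_\Gamma .
\]

\begin{proposition}\label{propeuler}
The Euler characteristic of $\cL$ is zero.
\end{proposition}

\begin{proof}
By inclusion--exclusion, it is enough to treat a nonempty intersection $F$ of faces indexed by elements of $\cN$. Let $\Gamma$ be one of the indices. Rotating $\theta_\Gamma$, while keeping $p$ and the other unit vectors fixed, commutes with $\sK$. It defines a circle action on $F$. We claim that this action has no fixed point.

Suppose that the class of $(p,\theta)$ is fixed. Since $\sK$ acts freely, there is a homomorphism $\gamma:S^1\to\sK$ whose action on $(p,\theta)$ agrees with the rotation. Thus $\gamma$ fixes $p$. It acts with weight $1$ on $z_\Gamma$, and with weight $0$ on the other boundary coordinates at $p$.

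Extend $\gamma$ to a one-parameter subgroup of $G$. For $0<|t|\le1$, the point $\gamma(t)g_p$ is obtained from $g_p$ by multiplying $z_\Gamma$ by $t$. Indeed this holds for $|t|=1$, and both sides are holomorphic in $t$. By Proposition \ref{propcpt},
\[
\cD_\beta(\varphi_{\gamma(t)g_p})\le M_\beta(\varphi_{\gamma(t)g_p})=w_\Gamma(\beta)\log|t|^{-2}+O(1).
\]
The potentials $\varphi_{\gamma(t)g_p}$ depend only on $s=\log|t|^{-2}$, and form a subgeodesic ray of linear growth. For a rational $\beta$ in the chamber we have $w_\Gamma(\beta)<0$, which contradicts (D). This proves the claim.

A rotation through an irrational multiple of $\pi$ is therefore a self-map of the compact polyhedron $F$ without fixed points. It is homotopic to the identity, so $\chi(F)=0$ by the Lefschetz fixed point theorem.
\end{proof}

\subsection{A cycle of low energy}

All chains below are singular chains with rational coefficients, and homology is reduced.

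\begin{proposition}\label{proplink}
Let $Q$ be a compact subset of the chamber. There is a constant $a_0$ such that the following holds.
\begin{enumerate}
\item If $\cN$ is empty, then $\cD_\beta\ge-a_0$ on $\cP$ for all $\beta\in Q$.
\item If $\cN$ is not empty, then for every $a>0$ there is a cycle $z$ in $\cP$ such that, for all $\beta\in Q$, we have $\cD_\beta\le-a$ on $z$, and $z$ does not bound any chain in $\{\cD_\beta<-a_0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{propcpt}, on any tame set $W$ we have
\begin{equation}\label{tamelow}
M_\beta\ge-C_W-C\sum_{\Gamma\in\cN}\log r_\Gamma^{-2}\qquad(\beta\in Q).
\end{equation}
If $\cN$ is empty, the claim follows from this and Propositions \ref{propenergy} and \ref{proptame}.

Suppose that $\cN$ is not empty. Then $\cL$ is nonempty and has Euler characteristic zero, so it contains a cycle $z_0$ which is nonzero in its reduced homology. Choose a neighbourhood $\Omega$ of $\cL$ in $\overline\cB$ which retracts onto $\cL$. Then $z_0$ does not bound in $\Omega$. By \eqref{tamelow}, for every tame set $W$ there is $a_W$ such that
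\begin{equation}\label{inOmega}
W\cap\{M_\beta<-a_W\}\subset\Omega\qquad(\beta\in Q).
\end{equation}

\emph{Step 1: moving the cycle into $\cB$.} For each face, choose a vector field on $\overline\cB$ that points inwards along this face and is tangent to all the others. Flow $z_0$ for unit time along the sum of the fields of the faces outside $\cN$. This flow preserves $\cL$, so we may assume that $r_\Gamma$ is bounded away from $0$ on $z_0$ for all $\Gamma\notin\cN$.

Now flow for a short time $s>0$ along the sum of the fields of the faces in $\cN$. We obtain cycles $z_s$ in $\cB$, homologous to $z_0$ in $\Omega$. On them, $r_\Gamma$ is uniformly bounded away from $0$ for $\Gamma\notin\cN$, while $\min_{\Gamma\in\cN}r_\Gamma\le Cs$. By Proposition \ref{propcpt}, the cycles $z_s$ lie in a single tame set $W_1$, and
\[
\max_{\beta\in Q}\ \max_{z_s}M_\beta\to-\infty\qquad\text{as }s\to0 .
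\]
Let $\iota:\cB\to\cP$ be the map $H\mapsto\varphi_H$. Since $\cD_\beta\le M_\beta$, the cycle $z:=\iota(z_s)$ satisfies $\cD_\beta\le-a$ when $s$ is small.

\emph{Step 2: deforming $\Pi_{c_2}\circ\iota$ to the identity.} For $H\in W_1$, follow the path $c\mapsto\Pi_c\varphi_H$ from $c_2$ to $c_1$, and then the geodesic of $\cB$ from $\Pi_{c_1}\varphi_H$ to $H$. This path depends continuously on $H$.

By Propositions \ref{propenergy} and \ref{proptame}, its first part stays in a fixed tame set and satisfies $M_\beta\le\cD_\beta(\varphi_H)+C\le M_\beta(H)+C$. Its second part has bounded length, so its points are translates of $H$ by a fixed compact subset of $G$. Such translations change each $r_\Gamma$ by a bounded factor, because $\Gamma$ is invariant.

Hence the whole homotopy lies in a fixed tame set $W_2$, and raises $M_\beta$ by at most a constant. By \eqref{inOmega}, for small $s$ the cycle $\Pi_{c_2}(z)$ is homologous to $z_s$, and so to $z_0$, in $\Omega$.

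\emph{Step 3: conclusion.} By Propositions \ref{propenergy} and \ref{proptame} and by \eqref{inOmega}, there is $a_0$ such that $\Pi_{c_2}$ maps $\{\cD_\beta<-a_0\}$ into $\Omega$ for all $\beta\in Q$. If $z$ bounded a chain in this set, then $\Pi_{c_2}(z)$ would bound in $\Omega$. So would $z_0$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

\subsection{A deformation of the space of potentials}

Fix a stable $\beta$, and write $\lambda=\lambda(\beta)$. For $\varphi\in\cP$, define $T\varphi\in\cP$ by
\[
\MA(T\varphi)=\frac{e^{-\lambda\varphi}\mu_\beta}{\int e^{-\lambda\varphi}d\mu_\beta}.
\]
By (A), the map $T$ is continuous. Its fixed points are the solutions of \eqref{ke}.

\begin{lemma}\label{lemT}
For $\varphi\in\cP$ and $0\le s\le1$, we have
\[
\cD_\beta\big((1-s)\varphi+sT\varphi\big)\le\cD_\beta(\varphi)-s\lambda\,\cJ(T\varphi,\varphi).
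\]
If \eqref{ke} has no solution, then for each $R$ the function $\cJ(T\varphi,\varphi)$ has a positive lower bound on $\{J\le R\}$.
\end{lemma}

\begin{proof}
Put $\varphi_s=(1-s)\varphi+sT\varphi$. Jensen's inequality gives
\[
-\log\int e^{-\lambda\varphi_s}d\mu_\beta\le-\log\int e^{-\lambda\varphi}d\mu_\beta+s\lambda\int(T\varphi-\varphi)\MA(T\varphi).
\]
Together with the concavity of $E$, this proves the first claim.

Suppose that $J(\varphi_j)\le R$ and $\cJ(T\varphi_j,\varphi_j)\to0$. By (A), after passing to a subsequence, $\varphi_j\to\varphi$ in $L^1$. Also $T\varphi_j$ converges uniformly to some $\psi\in\cP$, with $\MA(\psi)$ proportional to $e^{-\lambda\varphi}\mu_\beta$, and the densities converge in $L^p$. The upper semicontinuity of $E$ gives $\cJ(\psi,\varphi)\le0$. Hence $\varphi=\psi$, and this function solves \eqref{ke}.
\end{proof}

\subsection{The min-max argument}

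The Ding functional is not monotone in the individual angles. It does become monotone, after rescaling, along the rays issuing from $\beta^0$, and this is what allows us to use Struwe's trick.

Let $\beta\ne\beta^0$ belong to a chamber, and put $\beta(t):=\beta^0+t(\beta-\beta^0)$. Choose $0<t_1<1<t_2$ so that $Q:=\beta([t_1,t_2])$ lies in the chamber. By (B), there are $\eta,C_0>0$ with $\cD_{\beta^0}\ge\eta J-C_0$. Put
\[
\cF_t:=\frac{\cD_{\beta(t)}+C_0}{t}.
\]
For $s<t$, concavity in $\beta$ gives $\cD_{\beta(s)}\ge\frac st\cD_{\beta(t)}+(1-\frac st)\cD_{\beta^0}$. It follows that
\begin{equation}\label{mono}
\cF_s-\cF_t\ge\Big(\frac1s-\frac1t\Big)\eta J\ge0 .
\end{equation}

Suppose first that $\cN$ is not empty. By Proposition \ref{proplink}, there are a number $a$ and a cycle $z$ such that $\max_z\cF_{t_1}<a$, and $z$ does not bound in $\{\cF_{t_2}<a\}$. For $t\in[t_1,t_2]$ define
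\[
\mathfrak h(t):=\inf\Big\{\max_w\cF_t:\ w\text{ is a chain in }\cP\text{ with }\partial w=z\Big\}.
\]
This is finite, since $\cP$ is convex. By \eqref{mono}, $\mathfrak h$ is nonincreasing, and $\mathfrak h(t)\ge a>\max_z\cF_t$.

If $\cN$ is empty, we put $\mathfrak h(t):=\inf_\cP\cF_t$, which is finite by Proposition \ref{proplink}. In this case the argument below applies with single points in place of chains.

\begin{lemma}\label{lemstruwe}
If $\mathfrak h$ is differentiable at $t\in(t_1,t_2)$, then \eqref{ke} has a solution for the angles $\beta(t)$.
\end{lemma}

\begin{proof}
Put $A:=|\mathfrak h'(t)|+2$. For each $s<t$ close to $t$, there is a chain $w$ with $\partial w=z$ and
\[
\max_w\cF_t\le\max_w\cF_s\le\mathfrak h(t)+A(t-s).
\]
Let $\varphi$ be a point of $w$ with $\cF_t(\varphi)\ge\mathfrak h(t)-(t-s)$. By \eqref{mono},
\[
J(\varphi)\le R:=(A+1)t_2^2/\eta .
\]

Suppose that there is no solution, and let $T$ be the map associated with $\beta(t)$. By Lemma \ref{lemT}, $T$ does not increase $\cF_t$, and it decreases $\cF_t$ by at least some $\theta>0$ on $\{J\le R\}$. The number $\theta$ does not depend on $s$. Therefore
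\[
\max_{T(w)}\cF_t\le\max\big\{\mathfrak h(t)-(t-s),\ \mathfrak h(t)+A(t-s)-\theta\big\},
\]
which is less than $\mathfrak h(t)$ when $s$ is close to $t$.

By Lemma \ref{lemT}, the linear homotopy between $z$ and $T(z)$ satisfies $\cF_t\le\max_z\cF_t<\mathfrak h(t)$. Adding it to $T(w)$ gives a chain with boundary $z$ on which $\cF_t<\mathfrak h(t)$. This contradicts the definition of $\mathfrak h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A monotone function is differentiable almost everywhere. By Lemma \ref{lemstruwe}, on each ray from $\beta^0$, equation \eqref{ke} is solvable at almost every point that lies in a chamber.

For each $R$, the set of $\beta\in O$ admitting a solution with $J\le R$ is closed in $O$, by (A). So the set of solvable $\beta$ is measurable. The chambers have full measure in $O$, and Fubini's theorem in polar coordinates shows that almost every $\beta\in O$ is solvable. Countably many such balls $O$ cover the stable angles that satisfy \eqref{window}.
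\end{proof}

\section{Proof of Theorem \ref{example}}\label{secex}

In this section $A(v)$ is the log discrepancy on $\prj^2$, and we compute $S(v)$ with respect to $\mathcal O(1)$. The plane is $K$-semistable, and so is $(\prj^2,qC)$ for a smooth conic $C$ and $0\le q\le\frac34$ \cite{lisun}. This means that
\begin{equation}\label{conic}
A(v)-q\,v(C)\ge(3-2q)S(v)\qquad(0\le q\le\tfrac34).
\end{equation}

\subsection{Stability}

For $\beta^0=(1,1,1,\frac13)$, the class $-(K_X+\Delta_{\beta^0})$ has degree $\frac13$. Since $v(D_4)\le A(v)$, we have $A_{\beta^0}\ge A/3\ge S$. So $\beta^0$ is stable.

Put $\beta^1:=(\frac23,\frac23,\frac54,1)$. The class $-(K_X+\Delta_{\beta^1})$ has degree $\frac{23}{12}$. The condition \eqref{window} holds at $\beta^1$, since $\frac14<\frac4{27}\cdot\frac{23}{12}$.

\begin{lemma}\label{lemdelta}
We have $\delta(\beta^1)\ge1$. That is, every divisorial valuation $v$ satisfies
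\begin{equation}\label{goal}
A(v)-\tfrac13\big(v(D_1)+v(D_2)\big)+\tfrac14v(D_3)\ge\tfrac{23}{12}S(v).
\end{equation}
\end{lemma}

\begin{proof}
The two conics meet only at $p=[0:1:0]$. Write $A=A(v)$, $S=S(v)$ and $m=\max\{v(D_1),v(D_2)\}$.

If the centre of $v$ is not $p$, then $v(D_1)$ or $v(D_2)$ vanishes. By \eqref{conic}, the left-hand side of \eqref{goal} is at least $A-\frac m3\ge\frac73S$.

Suppose now that the centre is $p$. Scale $v$ so that it takes the value $1$ on the maximal ideal. Then $v(D_3)\ge1$, and it suffices to show that
\begin{equation}\label{goal2}
A-\tfrac23m+\tfrac14\ge\tfrac{23}{12}S .
\end{equation}
If $S\le1$, this follows from $A-\frac23m\ge\frac53S$. If $S>1$ and $m\le2$, it follows from $A\ge3S$.

It remains to treat the case $m>2$, for which we use an adjunction argument in the spirit of \cite{az}. Work in the chart $y=1$, and let $\zeta$ be the equation of a conic $D_i$ with $v(\zeta)=m$. Then $(x,\zeta)$ are local coordinates at $p$, and $v(x)=1$. Let $v_0$ be the monomial valuation with weights $(1,m)$ in these coordinates, and put $e:=A-1-m\ge0$. Applying \eqref{conic} to $v_0$ with $q=\frac34$ gives
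\[
S(v_0)\le\tfrac23+\tfrac m6 .
\]
We claim that every nonzero local function $f$ satisfies
\begin{equation}\label{izumi}
v(f)\le(1+e/m)\,v_0(f).
\end{equation}

Write $m=q_2/q_1$ in lowest terms. Let $Y$ be the weighted blow-up with weights $(q_1,q_2)$, and let $F$ be its exceptional curve, so that $v_0=\mathrm{ord}_F/q_1$. We may assume that $v\ne v_0$. Since $v(\zeta^{q_1}/x^{q_2})=0$, the centre of $v$ on $Y$ is a point of $F$ which is not fixed by the torus. At this point $Y$ is smooth. We have $v(F)=1/q_1$ and $A_Y(v)-v(F)=e$.

The initial form of $f$ is a monomial times a polynomial in $\zeta^{q_1}/x^{q_2}$, of degree at most $d:=v_0(f)/m$. Hence the strict transform $\tilde f$ meets $F$ at the centre with multiplicity at most $d$. By inversion of adjunction, $v(\tilde f)\le d\,(A_Y(v)-v(F))=de$. Since $v(f)=v_0(f)+v(\tilde f)$, this proves \eqref{izumi}.

It follows that $S\le(1+e/m)S(v_0)\le\frac23+\frac m6+\frac e2$. The difference between the two sides of \eqref{goal2} is therefore at least
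\[
\Big(\frac54+\frac m3+e\Big)-\frac{23}{12}\Big(\frac23+\frac m6+\frac e2\Big)=\frac{m-2}{72}+\frac e{24}\ge0 . \qedhere
\]
\end{proof}

By the concavity noted after \eqref{TS}, every point of the open segment from $\beta^1$ to $\beta^0$ is stable. Since stability and \eqref{window} are open conditions, every neighbourhood of $\beta^1$ contains a nonempty open set of stable angles satisfying \eqref{window}.

\subsection{Unboundedness of the energy}

Take $\omega$ to be the Fubini--Study form in $c_1(L)$. For $g\in SL(3,\cx)$ put
\[
\phi_g:=3\log\frac{|g(x,y,z)|^2}{|(x,y,z)|^2},
\]
so that $\omega_{\phi_g}=g^*\omega$. The function $E(\phi_g)$ is an additive character of $SL(3,\cx)$, so it vanishes. Since $\MA(\phi_g)=e^{-\phi_g}dV$, we also have $M(\phi_g)=0$.

Let $f_i$ be the homogeneous equation of $D_i$. By \eqref{Mlin} and a change of variables,
\[
M_\beta(\phi_g)=-\sum_ib_i\int\log|f_i\circ g^{-1}|_{FS}^2\,dV+O(1)=-\sum_ib_i\log\|f_i\circ g^{-1}\|^2+O(1).
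\]
Consider the unipotent subgroup
\[
g_u(x,y,z)=(x+uz,\ y+2ux+u^2z,\ z),\qquad u\in\cx .
\]
It preserves $f_1$ and $f_2$, and $f_3\circ g_u^{-1}=x-uz$. The entries of $g_u^{\pm1}$ have degree at most $2$ in $u$, so $\big|\log\|f_4\circ g_u^{-1}\|^2\big|\le8\log|u|^2+C$ for large $|u|$. Therefore
\[
\cD_\beta(\phi_{g_u})\le M_\beta(\phi_{g_u})\le-(b_3-8|b_4|)\log|u|^2+C .
\]
At $\beta^1$ we have $b_3=\frac14$ and $b_4=0$. So for every $\beta$ near $\beta^1$, both functionals tend to $-\infty$ as $u\to\infty$. This completes the proof of Theorem \ref{example}. \qed

\begin{remark}
The family $u\mapsto\phi_{g_u}$ is not a subgeodesic ray of the kind allowed in (D), because it depends on the argument of $u$. The circles $|u|=\mathrm{const}$ illustrate the rotations used in Proposition \ref{propeuler}.
\end{remark}

\end{document}
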